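\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{question}[lemma]{Question}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\kk}{\Bbbk}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\defi}[1]{\textsf{#1}}

\begin{document}
\title{Murphy's Law for Hilbert function strata of fixed socle degree and type}
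\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Erman proved that the schemes parametrizing graded Artinian algebras with a given Hilbert function satisfy Murphy's Law. We determine when this remains true if the socle degree $s$ and the last value $t$ of the Hilbert function are fixed: it does exactly when $s\geq 4$, or $s=3$ and $t\geq 3$, and then level algebras suffice. We also show that every singularity type occurs on the whole Hilbert scheme of points at a local algebra with $\fm^4=0$ and $\dim\fm^3=3$, and that this fails for $\dim \fm^3\leq 2$.
\end{abstract}
\maketitle

\section{Introduction}
Deformation spaces of graded Artinian algebras can be arbitrarily singular, and it is natural to ask how short such an algebra can be. Following Vakil~\cite{vakil}, a \defi{singularity type} is a class of pointed schemes of finite type over $\ZZ$, under the equivalence relation generated by smooth pointed morphisms. A collection of schemes satisfies \defi{Murphy's Law} if every singularity type occurs on one of them.

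For a sequence $h=(1,h_1,\dots,h_s)$ of positive integers, the \defi{Hilbert function stratum} $\cH_h$ parametrizes the graded quotients of a polynomial ring with Hilbert function $h$. We call $s$ the \defi{socle degree}. A quotient is \defi{level} if its socle lies in degree $s$, and then $h_s$ is its \defi{type}. Erman~\cite{erman} showed that the strata $\cH_h$ satisfy Murphy's Law, and asked whether the Hilbert schemes of points do too. Jelisiejew~\cite{pathologies} noted that five variables suffice for the strata, and proved Murphy's Law up to retraction for the Hilbert scheme of points in $\AA^{16}$. Both arguments truncate the cone over one of Vakil's surfaces, so that $s$ and $h_s$ depend on the singularity.

\begin{question}\label{question}
For which pairs $(s,t)$ do the strata with socle degree $s$ and $h_s=t$ satisfy Murphy's Law?
\end{question}
\noindent For $s\leq 2$ the strata are smooth. For $s=3$ they can be reducible~\cite{cevv}. The loci of level algebras are studied in~\cite{cg}, and they too can be reducible~\cite{bi}. Our main result answers Question~\ref{question} for all pairs.

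\begin{thm}\label{thm}
Fix positive integers $s$ and $t$, and consider the strata $\cH_h$ with $h$ of the form $(1,h_1,\dots,h_{s-1},t)$.
\begin{enumerate}[\rm (a)]
\item If $s\geq 4$, or if $s=3$ and $t\geq 3$, then every singularity type occurs on one of these strata, at a level algebra.
\item In all other cases Murphy's Law fails. In fact, in every characteristic some singularity type occurs on none of these strata.
\end{enumerate}
\end{thm}

Thus the first Hilbert functions for which Murphy's Law holds are those of the form $(1,n,a,3)$. The number of variables cannot be bounded along with $s$, as this would leave only finitely many strata.

The proof does not use truncation. We start from an arrangement of lines in $\PP^2$ whose realization space has the desired singularity. We then build an algebra $A$ with $\PP(A_3)=\PP^2$, in which each line is assigned many variables $x$ such that $\PP(xA_2)$ is that line. The multiplication is supported on a Steiner triple system and is otherwise random. The linear syzygies among variables assigned to the same line force the arrangement to persist in every deformation of $A$. Higher socle degrees are reached by a trivial extension and a tensor product. Part (b) comes from Kronecker's classification of pencils of matrices.

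The same algebras answer Erman's question, with a sharp bound.

\begin{cor}\label{cor}
Fix $t\geq 3$. Every singularity type occurs on the Hilbert scheme of points of some $\AA^n$, at a level algebra with Hilbert function $(1,n,a,t)$. On the other hand, in every characteristic some singularity type occurs at no local algebra with $\fm^4=0$ and $\dim\fm^3\leq 2$.
\end{cor}

Several tools are borrowed. The arrangements come from Mn\"ev--Sturmfels universality, in the form proved by Lee and Vakil~\cite{lv}; Schmiermann~\cite{schmiermann} has used such arrangements for fixed loci of Quot schemes. Trivial extensions by the canonical module were used by Stanley~\cite{stanley} to produce Gorenstein algebras of socle degree four. The passage from a stratum to the Hilbert scheme by way of trivial negative tangents is Jelisiejew's method~\cite{elementary,pathologies}.

In \S\ref{sec:review} we collect background. We treat socle degree three in \S\ref{sec:three} and higher socle degrees in \S\ref{sec:higher}. In \S\ref{sec:fail} we treat the remaining cases and prove Theorem~\ref{thm}. Corollary~\ref{cor} is proved in \S\ref{sec:hilb}.

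\section{Review of Hilbert schemes and configurations}\label{sec:review}
Parameter spaces are defined over $\ZZ$. Points take values in an algebraically closed field $\kk$ of any characteristic, and tangent spaces are those of the fibers over $\kk$. Let $\Lambda$ be $\kk$ in characteristic zero and the ring of Witt vectors of $\kk$ otherwise. Smoothness of a morphism at a $\kk$-point can be checked after base change to $\Lambda$. We use the same letter for a free $\ZZ$-module and its base changes.

Let $S$ be a polynomial ring in $n$ variables. The stratum $\cH_h$ represents the functor of graded ideals $I\subseteq S$ such that each $(S/I)_d$ is locally free of rank $h_d$~\cite{hs}. The disjoint union of the strata is the fixed scheme of the Hilbert scheme of points of $\AA^n$ under dilation. We always take $n=h_1$; using more variables replaces $\cH_h$ by a locally trivial $\cH_h$-bundle over a Grassmannian.

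The tangent space to the Hilbert scheme at $I$ is $\Hom_S(I,S/I)$, and that of $\cH_h$ is its part of degree $0$. If $M$ is an $S/I$-module, then a derivation $S\to M$ restricts to an element of $\Hom_S(I,M)$. We call such elements \defi{trivial}. For $M=S/I$, the trivial elements of degree $-1$ come from translations, and those of degree $0$ come from linear changes of variables.

Fix $b\geq 3$, and put $B=\ZZ^b$ and $W=B^*$. Given a set $\mathcal D$ of three-element subsets of $\{1,\dots,e\}$, let $Y$ be the scheme of tuples $\ell=(\ell_1,\dots,\ell_e)$ of vectors in $B$ such that every $\ell_i\wedge\ell_j$ with $i\neq j$ is nowhere zero, and $\ell_i\wedge\ell_j\wedge\ell_l$ is zero for $\{i,j,l\}\in\mathcal D$ and nowhere zero for the other three-element subsets. We call $Y$ a \defi{configuration scheme of rank $b$}.

\begin{prop}\label{prop:mnev}
For each $b\geq 3$, every singularity type occurs at a point $\ell$ of a configuration scheme of rank $b$. For $b=3$ we may also assume:
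\begin{equation}\label{eqn:four}
\text{$e\geq 5$, and each line $\{\ell_i=0\}\subseteq\PP^2$ meets the others in at least four points.}
\end{equation}
\end{prop}
\begin{proof}
The main theorem of~\cite{lv} states that incidence schemes satisfy Murphy's Law. An incidence scheme parametrizes distinct marked points and distinct marked lines in $\PP^2_\ZZ$, where each point is required either to lie or not to lie on each line. The first four points form the standard frame, any two marked lines are required to share a marked point, and each marked line has at least three marked points.

Allowing an arbitrary frame multiplies such a scheme by $\operatorname{PGL}_3$, and choosing equations $\ell_i$ for the lines is a torsor under a torus. Let $\mathcal D$ consist of the triples of lines through a common marked point. No other triple is concurrent, so forgetting the points gives a map to $Y$. This map is smooth: a point on two or more lines is determined by them, and any other point moves in an open subset of a line or of the plane. Adding five general lines is a smooth choice, and it ensures \eqref{eqn:four}.

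For $b>3$, view the $\ell_i$ as points $p_i$ of the dual plane. Choose a general point $o$, two general lines through $o$, and a general line through each $p_i$, meeting those two lines in $p_i'$ and $p_i''$. These choices are smooth. Add $o$ and all $p_i',p_i''$ to the configuration. The new collinear triples are the sets $\{p_i,p_i',p_i''\}$ and the triples on either line through $o$. Let $Y_3$ and $Y_b$ be the configuration schemes of ranks $3$ and $b$ for the enlarged set of triples. On $Y_b$, the vectors indexed by $o,p_1',p_1''$ span a subbundle of rank three, and the collinearities force it to contain all the other vectors. So $Y_b$ is a locally trivial $Y_3$-bundle over a Grassmannian.
\end{proof}

The next lemma compares a scheme with a fixed scheme of $\GG_m$. It applies to our Hilbert schemes when $\GG_m$ scales some of the variables, since the charts defined by monomial bases are invariant.

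\begin{lemma}\label{lem:criterion}
Let $X$ and $Z$ be of finite type over $\ZZ$, and let $\GG_m$ act on $X$ with an invariant affine open cover. Suppose that $f\colon Z\times\AA^r\to X$ restricts to a morphism $Z\times 0\to X^{\GG_m}$ which is smooth at $z$, and put $x=f(z,0)$. If $T_xX$ is spanned by its part of weight zero and the image of $T_0\AA^r$, then $f$ is smooth at $(z,0)$.
\end{lemma}
\begin{proof}
Work over $\Lambda$. Lift a homogeneous basis of the cotangent space at $x$ to tuples of homogeneous functions, $u$ of weight zero and $v$ of nonzero weights. Then $\widehat\cO_{X,x}=\Lambda[[u,v]]/\mathfrak a$. The fixed scheme is defined by $v=0$, so its complete local ring is $\Lambda[[u]]/\mathfrak a_0$, where $\mathfrak a_0=\{g(u,0): g\in\mathfrak a\}$. Hence the complete local ring of $Z\times\AA^r$ is $\Lambda[[u,u',w]]/\mathfrak b$, where $w$ denotes the coordinates of $\AA^r$ and $\mathfrak b$ is generated by $\mathfrak a_0$.

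Lift $f^*$ to $\Phi\colon\Lambda[[u,v]]\to\Lambda[[u,u',w]]$ with $\Phi(u)\equiv u$ and $\Phi(v)\equiv 0$ modulo $(w)$. The hypothesis on tangent spaces says that $\Phi(u),\Phi(v)$ are part of a system of coordinates. For $g\in\mathfrak a$ we have $\Phi(g)-g(u,0)\in\mathfrak b\cap(w)=(w)\mathfrak b$. By Nakayama's lemma, $\Phi(\mathfrak a)$ generates $\mathfrak b$. So the complete local ring of $Z\times\AA^r$ is a power series ring over $\widehat\cO_{X,x}$.
\end{proof}

\section{Strata of socle degree three}\label{sec:three}
Throughout this section, $\ell$ is a $\kk$-point of a configuration scheme $Y$ of rank $b\geq 3$. Put $\ell_0=0$ and $L_i=\ker\ell_i\subseteq W$ for $0\leq i\leq e$. Thus $L_0=W$, and any two of the $L_i$ have nonzero intersection. Fix a finite set $\Sigma\subseteq W$ which contains $0$ and a basis of every intersection of one or more $L_i$.

Let $\Omega$ be the set of nonzero vectors of $\FF_2^m$. Its elements will be our variables, so we write $x*y$ for the sum in $\FF_2^m$. A \defi{triple} is a set $\{x,y,x*y\}$ with $x\neq y$ in $\Omega$. Two distinct variables lie in exactly one triple. We will give each $x\in\Omega$ a \defi{color} $c(x)\in\{0,\dots,e\}$, writing $\ell_x=\ell_{c(x)}$ and $L_x=L_{c(x)}$. We will also give each triple $\{x,y,z\}$ a \defi{label} in $\Sigma\cap L_x\cap L_y\cap L_z$. The following is a variant of the usual extension property of random graphs.

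\begin{lemma}\label{lem:probe}
For $m\gg0$ there are colors and labels with the following property. Let $G\subseteq\Omega$ have at most $2b+3$ elements, let $w,w'\in G$ (possibly equal), let $i,j$ be colors, and let $\lambda\in\Sigma\cap L_w\cap L_{w'}\cap L_i\cap L_j$. Then there is a variable $y$ outside the $\FF_2$-span of $G$ such that:
\begin{enumerate}[\rm (i)]
\item $y$ has color $i$, and $v=y*w$ has color $j$;
\item the triple through $y,w$ and the triple through $y,w'$ have label $\lambda$;
\item every other triple meeting both $G$ and $\{y,v\}$ has label $0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose the colors, and a provisional label in $\Sigma$ for each triple, uniformly and independently. Replace the provisional label of $\{x,y,z\}$ by $0$ if it is not in $L_x\cap L_y\cap L_z$.

Fix $G,w,w',i,j,\lambda$, and condition on a coloring of $G$ for which the hypothesis on $\lambda$ holds. Pick one $y$ in each nontrivial coset of the span of $G$. We can ensure (i)--(iii) for $y$ by prescribing the colors of $y$, $y*w$, $y*w'$ and the provisional labels of at most $2|G|$ triples, each having two elements in the coset of $y$. These events are independent for different cosets, and each has probability at least some $\epsilon>0$ not depending on $m$. Summing over all the data, the probability that the lemma fails is
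\[
O\bigl(2^{(2b+3)m}(1-\epsilon)^{2^{m-2b-3}-1}\bigr),
\]
which tends to zero.
\end{proof}

Fix such colors and labels. We call $(y,v)$ a \defi{probe} for $(G;w,w';\lambda)$, or for $(G;w;\lambda)$ when $w=w'$. The colors $i,j$ are $0$ unless we say otherwise.

Let $V$ be free with basis $\Omega$, and let $S=\Sym V$. Define $\mu\colon S_3\to W$ by sending $xyz$ to the label of $\{x,y,z\}$ if this is a triple, and all other monomials to $0$. Set
\[
I_d=\{f\in S_d:\mu(fS_{3-d})=0\}\ \text{ for } d\leq 3,\qquad I_d=S_d\ \text{ for } d\geq 4,\qquad A=S/I.
\]
Then $A$ is level, and $\mu$ embeds $A_2$ in $V^*\otimes W$. The square of each variable is zero in $A$. If a triple $\{w,y,v\}$ has label $\lambda$, then $yv=w^*\otimes\lambda$, where the $w^*$ form the dual basis of $\Omega$. In particular, a probe for $(G;w;\lambda)$ satisfies
\begin{equation}\label{eqn:probe}
yv=w^*\otimes\lambda,\qquad yx=vx=0\ \text{ for all } x\in G\setminus\{w\}
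\end{equation}
in $A$. Every color occurs, by Lemma~\ref{lem:probe} with $\lambda=0$. It follows that
\[
A_1=V,\qquad A_2=\bigoplus_{w\in\Omega}w^*\otimes L_w,\qquad A_3=W.
\]
So $A$ has Hilbert function $h=(1,n,a,b)$, where $n=|\Omega|$ and $a=\sum_w\dim L_w$. Note that $wA_2=L_w$.

\begin{prop}\label{prop:three}
The stratum $\cH_h$ has the same singularity type at $A$ as $Y$ has at $\ell$.
\end{prop}
\begin{proof}
For any map $\mu'\colon S_3\to W$, define a pairing of $V\otimes B$ with $S_2$ by $\langle w\otimes\beta,q\rangle=\beta(\mu'(wq))$. For $\ell'$ in $Y$, let $R(\ell')\subseteq V\otimes B$ be spanned by the $w\otimes\ell'_w$. Let $P$ be the scheme of pairs $(\ell',\mu')$ with $\langle R(\ell'),S_2\rangle=0$. This condition says that the value of $\mu'$ on each monomial $xyz$ is killed by $\ell'_x,\ell'_y,\ell'_z$. These three vectors span a subbundle on $Y$, so $P$ is a vector bundle over $Y$.

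Let $P^\circ\subseteq P$ be the open set where $\mu'$ is surjective and the induced maps
\[
(V\otimes B)/R(\ell')\to S_2^*\qquad\text{and}\qquad V\to S_2^*\otimes W
\]
are injective on fibers. It contains $(\ell,\mu)$. Over $P^\circ$, the formula defining $I$ gives a family of level algebras with Hilbert function $h$. Changing variables, we obtain a morphism
\begin{equation}\label{eqn:chart}
\GL(V)\times P^\circ\to\cH_h.
\end{equation}
It suffices to prove that this is smooth at $(1,\ell,\mu)$.

Let $T'\to T$ be a surjection of Artinian local $\Lambda$-algebras with residue field $\kk$, whose kernel $\fj$ is killed by the maximal ideal. Take a $T$-point $(g,\ell^T,\mu^T)$ deforming $(1,\ell,\mu)$, and a lift $A'$ over $T'$ of its image in $\cH_h$. After lifting $g$ and changing variables, we may assume that $g=1$. Lift the identification of the degree three part with $W$, so that $A'$ gives a lift $\mu'$ of $\mu^T$. By Nakayama's lemma, the pairing of $\mu'$ maps $V\otimes B$ onto $(A_2')^*\subseteq S_2^*$. Its kernel $R'$ is therefore a direct summand lifting $R(\ell^T)$.

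Fix a color $i\geq 1$ and a lift $\tilde\ell_i$ of $\ell_i^T$. For each variable $u$ of color $i$, choose an element of $R'$ of the form
\[
u\otimes\tilde\ell_i+\delta(u),\qquad \delta(u)=\sum_w w\otimes\delta_w(u),\quad\delta_w(u)\in\fj\otimes B.
\]
If $u$ and $y$ both have color $i$, then $\langle u\otimes\tilde\ell_i,yv\rangle=\langle y\otimes\tilde\ell_i,uv\rangle$ for every variable $v$. Hence
\begin{equation}\label{eqn:syzygy}
\langle\delta(u),yv\rangle=\langle\delta(y),uv\rangle.
\end{equation}
As $\fj$ is killed by the maximal ideal, both sides may be computed with $\mu$.

Let $w\neq u$ and $\lambda\in\Sigma\cap L_w\cap L_i$. Take a probe for $(\{u,w\};w;\lambda)$ with $y$ of color $i$. By \eqref{eqn:probe}, equation \eqref{eqn:syzygy} reads $\delta_w(u)(\lambda)=0$. Thus $\delta_w(u)\in\fj\ell_w+\fj\ell_i$.

Next let $u,u'$ have color $i$, and let $\lambda\in\Sigma\cap L_i$. Take a probe for $(\{u,u'\};u,u';\lambda)$ with $y$ of color $i$. Applying \eqref{eqn:syzygy} to $u$ with $v=y*u$, and to $u'$ with $v=y*u'$, gives
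\[
\delta_u(u)(\lambda)=\delta_y(y)(\lambda)=\delta_{u'}(u')(\lambda).
\]
So modulo $\fj\ell_i$, the element $\delta_u(u)$ equals some $\beta_i\in\fj\otimes B$ that does not depend on $u$.

We conclude that $\delta(u)\equiv\gamma(u)\otimes\ell_i+u\otimes\beta_i$ modulo $\fj R'$, for some $\gamma(u)\in\fj\otimes V$. With $\ell_i'=\tilde\ell_i+\beta_i$, this means that
\[
(u+\gamma(u))\otimes\ell_i'\in R'.
\]
Do this for every $i\geq1$, and put $\gamma(u)=0$ for $u$ of color $0$. After the change of variables $1+\gamma$, which is the identity over $T$, we have $u\otimes\ell'_u\in R'$ for all $u$.

It remains to check that $\ell'$ lies in $Y$. Let $\{i,j,l\}\in\mathcal D$. By Lemma~\ref{lem:probe}, there are $b-2$ triples with colors $i,j,l$ whose labels form a basis of $L_i\cap L_j\cap L_l$. The values of $\mu'$ on these monomials span a summand of rank $b-2$ which is killed by $\ell_i',\ell_j',\ell_l'$. Hence $\ell_i'\wedge\ell_j'\wedge\ell_l'=0$. Thus $(\ell',\mu')$ is a $T'$-point of $P^\circ$. It lifts $(\ell^T,\mu^T)$ and maps to $A'$.
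\end{proof}

For the later sections we need some tangent computations. Let $\omega=\Hom_\kk(A,\kk)$, graded by $\omega_d=A_{4-d}^*$. This is a faithful injective $A$-module with socle $\omega_4=\kk$. It is generated by $\omega_1=B$, because $A$ is level. We have
\[
\omega_2=(V\otimes B)/R(\ell)=\bigoplus_w w\otimes L_w^*.
\]
Write $\theta_w\in L_w^*$ for the components of $\theta\in\omega_2$. If $\{w,y,v\}$ has label $\lambda$, then $yv\,\theta=\theta_w(\lambda)$.

\begin{prop}\label{prop:trivial}
All elements of $\Hom_S(I,\omega)_{\leq 0}$ and of $\Hom_S(I,A)_{<0}$ are trivial.
\end{prop}
\begin{proof}
Call a monomial $xz$ \defi{null} if $x\neq z$ and $xz\in I$. Call an element of $I_2$ \defi{short} if it is a combination of at most $b+1$ squarefree monomials. Each squarefree quadratic monomial maps into a single summand $w^*\otimes L_w$ of $A_2$. So $I_2$ is spanned by the short elements and the squares of the variables.

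We also have $S_2I_2=S_4$. Indeed, consider a monomial $x_1x_2x_3x_4$ with $x_1x_2\notin I$ and $x_3\neq x_4$. Then $x_1x_2=w^*\otimes\lambda$ in $A$, and we may assume that $x_3\neq w$. A probe for $(\{w,x_3\};w;\lambda)$ has $x_1x_2-yv\in I_2$ and $yx_3\in I_2$, so the monomial lies in $S_2I_2$. Consequently, if $\varphi\in\Hom(I,\omega)_d$ with $d\leq 0$ kills $I_2$, then its image misses the socle, and $\varphi=0$. This settles the case $d\leq -2$.

Let $d=-1$. For null $xz$, choose $y\neq x$ of color $0$ with $yz$ null. The equation $y\varphi(xz)=x\varphi(yz)$ in $\omega_2$ gives $\varphi(xz)=0$. If $q$ is short or a square, choose $y$ of color $0$ whose product with each variable of $q$ is null. Then $y\varphi(q)=0$, so $\varphi(q)=0$.

Let $d=0$, and let $xz$ be null. For $w\notin\{x,z\}$ and $\lambda\in\Sigma\cap L_w$, a probe for $(\{x,z,w\};w;\lambda)$ gives
\[
\varphi(xz)_w(\lambda)=yv\,\varphi(xz)=xv\,\varphi(yz)=0.
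\]
For each $z$, fix $x'$ of color $0$ with $x'z$ null, and put $\beta_z=\varphi(x'z)_{x'}\in B$. For $\lambda\in\Sigma\cap L_x$, a probe for $(\{x,x',z\};x,x';\lambda)$ gives
\[
\varphi(xz)_x(\lambda)=yv\,\varphi(xz)=xv\,\varphi(yz)=\varphi(yz)_y(\lambda).
\]
The same computation holds with $x'$ and $y*x'$ in place of $x$ and $v$. Hence $\varphi(xz)_x$ is the restriction of $\beta_z$, and so $\varphi(xz)=x\beta_z+z\beta_x$. After subtracting the derivation $z\mapsto\beta_z$, we may assume that $\varphi$ kills all null monomials.

Let $q$ be short, let $w\in\Omega$ and $\lambda\in\Sigma\cap L_w$, and let $G$ consist of $w$ and the variables of $q$. For a probe for $(G;w;\lambda)$, each monomial of $yq$ is divisible by a null monomial. So $\varphi(q)_w(\lambda)=v\varphi(yq)=0$, and $\varphi(q)=0$.

Finally, we claim that $x\varphi(z^2)=0$ for all variables $x\neq z$. This is clear if $xz$ is null. Otherwise $xz=w^*\otimes\lambda$ with $w\neq z$. For a probe for $(\{w,z\};w;\lambda)$, the element $xz-yv$ is short and $yz$ is null, and the claim follows from $xz^2=z(xz-yv)+v(yz)$. Probes with $z\in G$ now show that all components of $\varphi(z^2)$ vanish. This proves the statement about $\omega$.

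Multiplication by the identity element of $\omega_1\otimes W=\End(W)$ embeds $A$ in $\omega\otimes W$, raising degrees by one. So a homogeneous $\varphi\in\Hom(I,A)_{<0}$ is zero unless it has degree $-1$, in which case it is induced by a derivation $z\mapsto E_z\in\End(W)$. Choose $x$ of color $0$ with $xz$ null. The $x$-component of $\varphi(xz)$ in $\omega_2\otimes W$ is $E_z$. It is also a scalar, because $\varphi(xz)\in A_1$. Thus the derivation takes values in $A$.
\end{proof}

\section{Strata of higher socle degree}\label{sec:higher}
We keep the notation of \S\ref{sec:three}, and we now assume that $b=3$ and that \eqref{eqn:four} holds.

\begin{lemma}\label{lem:ext}
For $d\leq 0$ we have $\Hom_A(\omega,A)_d=0$ and $\Ext^1_A(\omega,A)_d=0$.
\end{lemma}
\begin{proof}
A map $\omega\to A$ of degree $d$ sends $\ell_i$ to an element of $A_{\leq 1}$ which is killed by all variables of color $i$. Probes with $y$ of color $i$ and $0\neq\lambda\in L_w\cap L_i$ show that this element is zero. Since the $\ell_i$ span $B$, the map is zero.

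For a color $c$, let $\Theta_c$ be the kernel of the evaluation map $L_c\otimes B\to\kk$. It is spanned by the tensors $\lambda\otimes\beta$ with $\beta(\lambda)=0$. We first prove the following claim.
\begin{quote}
Let $\chi\colon\Theta_c\to W$ be linear. Suppose that $\chi(\lambda\otimes\ell_i)\in\kk\lambda$ whenever $\lambda\in L_c$ spans $L_i\cap L_j$ for distinct $i,j\geq 1$. Then there is $p\in W$ such that $\chi$ is the restriction of $\lambda\otimes\beta\mapsto\beta(p)\lambda$.
\end{quote}
For $\xi\in W$, the expression $\lambda\wedge\chi(\lambda\otimes\det(\lambda,\xi,-))$ is a cubic form in $\lambda\in L_c$. It vanishes when $\lambda$ spans $L_i\cap L_j$, because $\ell_i$ and $\ell_j$ then span $\lambda^\perp$. By \eqref{eqn:four}, it vanishes on each line of the arrangement contained in $\PP(L_c)$, and hence identically. So $\chi(\lambda\otimes\lambda^\perp)\subseteq\kk\lambda$ for all $\lambda\in L_c$. Let $Q=(W\otimes\cO)/\cO(-1)$ on $\PP(L_c)$. Then $\chi$ defines a map $\cO(-1)\otimes Q^*\to\cO(-1)$, that is, a section of $Q$. This section comes from some $p\in W$, since $H^1(\cO(-1))=0$. The claim follows.

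Let $M$ be the kernel of $A\otimes B\to\omega$, with $B$ in degree one. Then
\[
M_2=R(\ell),\qquad M_3=\bigoplus_w w^*\otimes\Theta_{c(w)},\qquad M_4=\Theta_0,\qquad M_{\geq 5}=0.
\]
We must extend each $\psi\in\Hom_A(M,A)_d$ to $A\otimes B$. Since $A$ is level, $\psi$ is determined by its restriction $M_{3-d}\to A_3=W$. In particular $\psi=0$ if $d\leq -2$.

Let $\lambda\in\Sigma\cap L_w$ span $L_i\cap L_j$. Take a probe for $(\{w\};w;\lambda)$ with $y$ of color $i$. We may give $v$ either color $i$ or color $j$. If $d=0$, then
\[
\psi(w^*\otimes\lambda\otimes\ell_i)=v\,\psi(y\otimes\ell_i)\in vA_2=L_v.
\]
Using both colors, this vector lies in $\kk\lambda$. The claim gives a vector $p_w$ for each $w$, and the map $\beta\mapsto\sum_w\beta(p_w)w$ extends $\psi$. If $d=-1$, take $w$ of color $0$. Then $\psi(\lambda\otimes\ell_i)=v\,\psi(wy\otimes\ell_i)$ lies in $\kk\lambda$ for the same reason. The claim gives a vector $p$, and the map $\beta\mapsto\beta(p)$ extends $\psi$.
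\end{proof}

Fix $t\geq 1$, put $N=\omega^{\oplus t}$, and let $C=A\oplus N$ be the trivial extension, in which $N^2=0$. It is generated by $C_1=V\oplus N_1$. Its socle is $N_4$, because $\omega$ is faithful. So $C$ is level of socle degree four and type $t$.

Write $C=S'/J$, where $S'=\Sym(V\oplus N_1)$. Besides the degree, $S'$ has a grading by \defi{weight}, in which $V$ has weight $0$ and $N_1$ has weight $1$. The ideal $J$ is generated by $I$, by $K=\ker(S\otimes N_1\to N)$, and by $\Sym^2N_1$. These have weights $0$, $1$ and $2$.

\begin{lemma}\label{lem:tangentC}
Let $\varphi\in\Hom_{S'}(J,C)$ have degree $d\leq 0$ and weight $p$, with $(d,p)\neq(0,0)$. Then $\varphi$ is trivial, unless $t=1$ and $(d,p)=(0,-2)$. In that case $\varphi$ kills $I$ and $K$, and
\[
\nu(w\otimes\beta\beta'\beta'')=\beta''\bigl(w\,\varphi(\beta\beta')\bigr)
\]
defines a linear form on $V\otimes\Sym^3B$ which vanishes on $R(\ell)\cdot\Sym^2B$.
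\end{lemma}
\begin{proof}
Since $C$ has weights $0$ and $1$, we may assume that $-2\leq p\leq 1$.

If $p=1$, then $\varphi$ is determined by its restriction $I\to N$, and Proposition~\ref{prop:trivial} applies.

If $p=0$, then $d<0$. By Proposition~\ref{prop:trivial} we may subtract a derivation and assume that $\varphi(I)=0$. Then $\varphi|_K$ induces a map from $\ker(A\otimes N_1\to N)$ to $N$. This extends to $A\otimes N_1$, since $N$ is injective. The extension is zero because $N_{1+d}=0$.

If $p=-1$, then $\varphi(I)=0$, and $\varphi|_K$ induces a map from $\ker(A\otimes N_1\to N)$ to $A$. This extends to $A\otimes N_1$ by Lemma~\ref{lem:ext}. After subtracting the corresponding derivation, $\varphi(K)=0$. What remains is an $A$-bilinear map $N\times N\to N$ of degree $d$, that is, an element of $\Hom_A(N,\End_A N)_d$. As $\End_AN=A^{\oplus t^2}$, it vanishes by Lemma~\ref{lem:ext}.

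If $p=-2$, then $\varphi$ kills $I$ and $K$, and it induces a symmetric $A$-bilinear map $\pi\colon N\times N\to A$. Linearity over $S'$ gives
\[
\pi(\theta,\theta')\theta''=\pi(\theta,\theta'')\theta'\qquad\text{for all }\theta,\theta',\theta''\in N.
\]
For $\theta\in N_1$, the map $\pi(\theta,-)$ has degree $d+1$. So $\pi=0$ if $d<0$, by Lemma~\ref{lem:ext}. If $t\geq 2$, take $\theta'$ and $\theta''$ in different copies of $\omega$. Then both sides of the identity vanish, and $\pi=0$ because $\omega$ is faithful. If $t=1$ and $d=0$, the identity shows that the formula for $\nu$ is symmetric in $\beta,\beta',\beta''$. It vanishes for $\beta''=\ell_w$, since $wA_2=L_w$.
\end{proof}

\begin{prop}\label{prop:four}
The stratum containing $C$ has the same singularity type at $C$ as $Y$ has at $\ell$.
\end{prop}
\begin{proof}
Let $X$ be this stratum, with $\GG_m$ acting by weight. Form the trivial extension in the family over $P^\circ$, and change variables. This gives a morphism
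\[
Z=\GL(V)\times\GL(N_1)\times P^\circ\to X^{\GG_m}.
\]
We check that it is smooth at $(1,1,\ell,\mu)$. With $T'\to T$ as before, a lift of the image of a $T$-point has the form $A'\oplus N'$, with $N'$ an $A'$-module that is free over $T'$. By the smoothness of \eqref{eqn:chart}, the algebra $A'$ comes from a lift in $\GL(V)\times P^\circ$. The $T'$-dual of $N'$ is $T'$-flat, and its reduction to $T$ is free of rank $t$ over $A'\otimes T$, with a given basis. Lifting this basis identifies $N'$ with $t$ copies of the dual of $A'$. In degree one, this identification supplies the lift in $\GL(N_1)$.

We now apply Lemma~\ref{lem:criterion}. The trivial tangent vectors of nonzero weight are obtained from the unipotent changes of variables given by $\Hom(V,N_1)$ and $\Hom(N_1,V)$. For $t\geq 2$ there are no other tangent vectors of nonzero weight, by Lemma~\ref{lem:tangentC}. So we obtain a morphism $Z\times\AA^r\to X$ which is smooth at our point, as desired.

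For $t=1$ we first enlarge the family. Over $P^\circ$, with its universal pair $(\ell',\mu')$, the linear forms $\nu$ on
\[
(V\otimes\Sym^3B)/(R(\ell')\cdot\Sym^2B)=\bigoplus_w w\otimes\Sym^3(B/\ell'_w)
\]
make up a vector bundle. Given $\nu$, define a linear form $F$ on $S'_4$ as follows. In weight one put $F(f\beta)=\beta(\mu'(f))$, in weight three put $F=\nu$, and in even weights put $F=0$. Consider the maps $S'_d\to(S'_{4-d})^*$ defined by $F$. They are split injective for $d\leq 1$, and hence surjective for $d\geq 3$. For $d=2$, the map is the direct sum of
\[
V\otimes B\to(S_2\oplus\Sym^2B)^*
\]
and its transpose, and the displayed map induces a split injection of $(V\otimes B)/R(\ell')$. So the kernels of all these maps define a family in $X$, which is the trivial extension when $\nu=0$.

Let $\varphi$ and $\nu$ be as in Lemma~\ref{lem:tangentC}. Over $\kk[\epsilon]/(\epsilon^2)$, the ideal attached to $\epsilon\nu$ contains $I$, $K$ and the elements $\beta\beta'-\epsilon\varphi(\beta\beta')$. So the enlarged family supplies all tangent vectors of weight $-2$. After trivializing the bundle near $(\ell,\mu)$, Lemma~\ref{lem:criterion} applies as before.
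\end{proof}

\begin{prop}\label{prop:tensor}
Let $s\geq 5$. The algebra $D=C[z]/(z^{s-3})$ is level of socle degree $s$ and type $t$. Its stratum has the same singularity type at $D$ as $Y$ has at $\ell$.
\end{prop}
\begin{proof}
Put $r=s-3$. The socle of $D$ is $z^{r-1}C_4$, which gives the first statement. Let $X$ and $X'$ be the strata of $C$ and $D$, and let $\GG_m$ act on $X'$ by scaling $z$. An invariant deformation of the ideal of $D$ has the form $\bigoplus_{j<r}z^jJ^{(j)}\oplus(z^r)$, where $J^{(0)}\subseteq\dots\subseteq J^{(r-1)}$ are deformations of $J$. These have the same Hilbert function, so they are equal. Thus $X\to (X')^{\GG_m}$ is \'etale at $C$.

A tangent vector $\varphi$ to $X'$ at $D$ is determined by $\varphi(z^r)\in D_r$ and by $\varphi|_J=\sum_{j<r}z^j\varphi_j$, where $\varphi_j\in\Hom(J,C)_{-j}$. By Lemma~\ref{lem:tangentC}, the map $\varphi_1$ is trivial and $\varphi_j=0$ for $j\geq 2$. Now enlarge the family over $X$. Replace $z^r$ by an arbitrary form of degree $r$ which is monic in $z$, and substitute $x+\alpha_xz$ for each variable $x$ of $S'$, with arbitrary scalars $\alpha_x$. This is a flat family over the product of $X$ with an affine space, and it realizes every choice of $\varphi(z^r)$ and $\varphi_1$. We conclude by Lemma~\ref{lem:criterion} and Proposition~\ref{prop:four}.
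\end{proof}

\section{Strata where Murphy's Law fails}\label{sec:fail}
Let $\FF$ be a prime field. We say that a point of a scheme $X$ is \defi{accessible} if it lies in the image of a morphism to $X$ from a geometrically irreducible $\FF$-scheme of finite type.

\begin{prop}\label{prop:accessible}
If $h$ has socle degree at most two, or if $h=(1,n,a,t)$ with $t\leq 2$, then every point of $\cH_h\otimes\FF$ is accessible.
\end{prop}
\begin{proof}
In socle degree at most two the stratum is a Grassmannian. Otherwise, let $V=S_1$ and let $B$ have rank $t$. A point of $\cH_h$ is given by a surjection $\mu\colon S_3\to B^*$, together with an $a$-dimensional subspace of $S_2^*$ containing the image of the induced map $V\otimes B\to S_2^*$. Let $R$ be the kernel of the latter map.

We claim that, after changing bases in $V$ and $B$, the subspace $R$ belongs to a family $R_\alpha\subseteq V\otimes B$ over an open subset $\Delta$ of an affine space over $\FF$, such that the dimension of
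\begin{equation}\label{eqn:cubics}
(S_3\otimes B)/S_2R_\alpha
\end{equation}
is constant. For $t=1$, take the constant family given by a coordinate subspace.

For $t=2$, the inclusion $R\subseteq V\otimes B$ is a pencil of linear maps $R\to V$. Kronecker's theorem~\cite[Chapter~XII]{gantmacher} writes it as a direct sum of blocks $R_j\subseteq V_j\otimes B$ of two kinds. A singular block has $\dim R_j=\dim V_j\pm1$; it is determined up to isomorphism by these dimensions, and is defined over $\FF$. A regular block is a Jordan block, determined by its size and an eigenvalue in $\PP^1$. The group $\GL(B)$ preserves the class of each singular block, and it acts on the eigenvalues in the usual way.

We may assume that all eigenvalues are finite. Keep the sizes of the blocks and the coincidences among eigenvalues fixed, and let $\alpha\in\Delta$ be the tuple of distinct eigenvalues. The decomposition $V=\bigoplus V_j$ gives a multigrading on \eqref{eqn:cubics}. Each graded piece depends on at most three blocks, and so on at most three eigenvalues. Since $\GL(B)$ is $3$-transitive on $\PP^1$, the dimension of that piece does not depend on $\alpha$. This proves the claim.

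As $\Delta$ is reduced, the duals of the spaces \eqref{eqn:cubics} form a vector bundle over $\Delta$, whose points are maps $\mu$. Restrict to the open set where $\mu$ is surjective and the kernel of $V\otimes B\to S_2^*$ is exactly $R_\alpha$. There the choices of the $a$-dimensional subspace form a Grassmann bundle. The product of this bundle with $\GL(V)$ is geometrically irreducible, and its image in $\cH_h$ contains the given point.
\end{proof}

Choose $\tau\in\overline\FF$ of degree greater than six over $\FF$, and let
\[
\Gamma=\Spec\ \FF(\tau)[x,y]\big/\bigl((xy(x-y)(x-\tau y))+(x,y)^5\bigr).
\]
This defines a singularity type. (If $\FF=\mathbb Q$, use the generic point of a model over $\ZZ$.)

\begin{lemma}\label{lem:galois}
A scheme $X$ of finite type over $\ZZ$ does not have the singularity type of $\Gamma$ at any accessible point.
\end{lemma}
\begin{proof}
Suppose that $X$ has this type at $p$. Two pointed schemes of the same type receive smooth maps from a common pointed scheme~\cite[Lemma~2.1]{pathologies}. So there is an $\FF$-scheme $Z$ with a smooth map to $\Gamma$ and a smooth surjection onto an open neighborhood $U$ of $p$ in $X\otimes\FF$.

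The scheme $Z_{\overline\FF}$ is a disjoint union of open pieces indexed by the conjugates $\tau'$ of $\tau$. Consider the tangent cone of $U_{\overline\FF}$ at a closed point in the image of the piece indexed by $\tau'$. Up to a scalar, its ideal has a unique element of lowest degree. This element defines four hyperplanes in a pencil, with cross-ratio $\tau'$ in a suitable order. So the point determines the set $[\tau']$ of at most six cross-ratios obtained by reordering.

Thus $U_{\overline\FF}$ is a disjoint union of open sets indexed by the classes $[\tau']$, and the Galois group permutes them. None of them is stable, because $\tau'$ has more than six conjugates. If $p$ were accessible, some geometrically irreducible $\FF$-scheme would map to $U$. Its base change to $\overline\FF$ would map into just one of these open sets, which would then be stable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
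For (a), realize the given singularity type on a configuration scheme, using Proposition~\ref{prop:mnev}. If $s=3$, take $b=t$ and apply Proposition~\ref{prop:three}. If $s\geq 4$, take $b=3$ and apply Proposition~\ref{prop:four} or Proposition~\ref{prop:tensor}. For (b), Proposition~\ref{prop:accessible} and Lemma~\ref{lem:galois} show that the type of $\Gamma$ does not occur, for any choice of the prime field $\FF$.
\end{proof}

\section{The Hilbert scheme of points}\label{sec:hilb}
Let $h$ have socle degree at most three, and let $E\to\cH_h$ be the vector bundle whose fiber at $A=S/I$ is $\Hom(I_2,A_3)$. For $\psi$ in this fiber, put
\[
I_\psi=\{q+f: q\in I_2,\ f\in S_3,\ f\bmod I_3=\psi(q)\}+S_{\geq 4}.
\]
This is an ideal, because $S_1I_2\subseteq I_3$. The quotients $S/I_\psi$ form a locally free family. Allowing translations, we obtain a morphism from $E\times\AA^n$ to the Hilbert scheme of points of $\AA^n$.

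\begin{proof}[Proof of Corollary~\ref{cor}]
Fix a singularity type, and let $A=S/I$ be the corresponding algebra of \S\ref{sec:three}, with $b=t$. The elements of $\Hom(I,A)$ of negative degree come from translations, by Proposition~\ref{prop:trivial}. Since $I_1=0$ and $A_{\geq 4}=0$, the part of positive degree embeds in $\Hom(I_2,A_3)$, and so comes from the fiber of $E$. We apply Lemma~\ref{lem:criterion} to the dilation action, trivializing $E$ near $A$. It shows that the morphism from $E\times\AA^n$ is smooth at $A$. Hence the Hilbert scheme and $\cH_h$ have the same singularity type at $A$, and this is the given type by Proposition~\ref{prop:three}.

Now consider a local $\kk$-algebra with $\fm^4=0$ and $\dim\fm^3\leq 2$. Embedded deformations of a finite scheme are smooth over its abstract deformations (see~\cite[\S1]{pathologies}), so the singularity type does not depend on the embedding. We may therefore embed the algebra minimally, with support at the origin. Its ideal is then some $I_\psi$, where $I$ defines the associated graded algebra. By Proposition~\ref{prop:accessible}, the point $I$ of the stratum is accessible. Pulling back $E$ shows that $I_\psi$ is an accessible point of the Hilbert scheme. By Lemma~\ref{lem:galois}, the singularity type there is not that of $\Gamma$.
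\end{proof}

\end{document}
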